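# The Hartman–Grobman theorem for semilinear parabolic equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a semilinear parabolic equation is topologically conjugate to its linearization near a hyperbolic equilibrium if and only if it has backward uniqueness there. No spectral gap is needed. The result applies to every hyperbolic steady state of the forced Navier–Stokes equations with no-slip boundary conditions, and to reaction–diffusion–advection systems on smooth bounded domains of any dimension. We also linearize the whole basin of a stable equilibrium, and we prove the reduction principle at non-hyperbolic equilibria.

## 1. Introduction

The Hartman–Grobman theorem holds for invertible dynamics in Banach spaces [Pu]. Parabolic semiflows are not invertible, and for them it has been known only in special cases.

- Lu [Lu] and Bates–Lu [BL] proved it for equations whose spectra have growing gaps, such as one-dimensional reaction–diffusion and Cahn–Hilliard equations.
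- Aulbach–Garay [AG] obtained partial linearizations of noninvertible maps.
- Liu, Lu and Shi [LLS] proved it for the unforced Navier–Stokes equations on $\mathbb T^3$, near zero, in $H^s$ with $s>7/2$. They use the Foias–Saut normalization [FS] and Fourier analysis of the transport term. Their introduction also describes companion results for two-dimensional semilinear equations and for reaction–diffusion equations on tori.

We prove a general theorem. Consider
$$\dot u=-Au+F(u)\tag{1}$$
in the framework of Henry [He], under the following standing assumption.

**(H)** $Y$ is an infinite-dimensional real reflexive Banach space with the approximation property, for example a Hilbert space or a complemented subspace of $L^p$, $1<p<\infty$. The operator $A$ is sectorial on $Y$ with compact resolvent. The generalized eigenvectors of $A$ and of $A^*$ span dense subspaces, after complexification. The phase space is the fractional power space $X=Y^\alpha$, $0\le\alpha<1$, and $F$ is a $C^1$ map from an open subset of $X$ to $Y$.

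Let $\varphi_t$ be the semiflow, $u_*$ an equilibrium, and $L=-A+DF(u_*)$. The completeness assumption concerns only the principal part $A$. Nothing is assumed about gaps, multiplicities, growth of eigenvalues, or the eigenvectors of $L$.

A *local conjugacy* is a homeomorphism between open neighbourhoods of two equilibria that matches the equilibria and the orbit segments in these neighbourhoods, preserving time. *Backward uniqueness* holds in a set if any two solutions $[0,t]\to X$ that stay in the set and agree at time $t$ are equal.

**Theorem A.** *Let $u_*$ be hyperbolic. Then $\varphi_t$ is locally conjugate at $u_*$ to $e^{tL}$ if and only if backward uniqueness holds near $u_*$. For fixed $A$ and $X$, two such equilibria, possibly of different nonlinearities, are locally conjugate if and only if they have the same Morse index.*

Backward uniqueness holds whenever $F$ is real analytic, since solutions are then analytic in $t>0$ [He, §3.4]. It also holds under the following condition.

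**(L)** $Y$ embeds continuously in a Hilbert space $\mathsf H$, on which $A$ has a self-adjoint extension $\mathsf A\ge0$. The space $X$ embeds in $\mathsf V=D(\mathsf A^{1/2})$, and $\|F(u)-F(v)\|_{\mathsf H}\le C\|u-v\|_{\mathsf V}$ locally uniformly for $u,v\in X$.

This follows from a classical theorem [BT]: if $w\in L^2(0,t;D(\mathsf A))\cap H^1(0,t;\mathsf H)$, $\|\dot w+\mathsf Aw\|_{\mathsf H}\le C\|w\|_{\mathsf V}$ and $w(t)=0$, then $w\equiv0$.

**Theorem B (global linearization).** *Suppose that $F$ is defined on $X$ and Lipschitz on bounded sets, and that the spectra of $-A$ and $L$ lie in $\{\operatorname{Re}\lambda<0\}$. Suppose that backward uniqueness holds in the basin of attraction of $u_*$. Then there is a homeomorphism $\mathcal H$ of the whole basin onto an open subset of $X$ with $\mathcal H\varphi_t=e^{-tA}\mathcal H$ for all $t\ge0$.*

The image cannot always be $X$. For $u_t=u_{xx}-u^3$ on an interval, $\varphi_1$ has bounded range, whereas $e^{-A}$ has dense range.

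**Theorem C (reduction principle).** *Assume (L), and let $u_*$ be any equilibrium. Then $\varphi_t$ is locally conjugate at $u_*$ to the product of the flow on a local centre-unstable manifold and the restriction of $e^{tL}$ to its stable subspace.*

For ordinary differential equations this is the reduction principle of Shoshitaishvili [Sh].

**Corollary.** *(i) Consider the Navier–Stokes equations in dimension $D=2$ or $3$ with a smooth time-independent force. On a smooth bounded domain with no-slip conditions, let $X$ be $H^1_{0,\sigma}$, $L^p_\sigma$ or $W^{1,p}_{0,\sigma}$, where $D<p<\infty$. On $\mathbb T^D$, with zero means, let $X=H^s_\sigma$, where $s>D/2-1$. Then the semiflow is locally conjugate to its linearization at every hyperbolic steady state. On the basin of any linearly stable steady state, it is conjugate to the Stokes semigroup on an open set. Theorem C applies in $W^{1,p}_{0,\sigma}$.*

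*(ii) The local conjugacies of Theorems A and C exist for all systems $\partial_tu_i=\nu_i\Delta u_i+f_i(x,u,\nabla u)$ with $\nu_i>0$ and $f\in C^1$, on smooth bounded domains in $\mathbb R^D$, with Dirichlet or Neumann conditions. Here $Y=L^p$, $\max(D,2)<p<\infty$, and $\frac12+\frac D{2p}<\alpha<1$.*

In particular, the unforced two-dimensional Navier–Stokes flow is linearizable on its entire phase space. In three dimensions, the theorem of [LLS] extends from a small neighbourhood of zero to all globally regular data, and from $s>7/2$ to $s>1/2$. We make no claim about differentiability of the conjugacies.

**Method.** High Galerkin approximations of (1) are conjugate to one another by maps close to the identity. An infinite composition of such maps intertwines a linear semigroup with $\varphi_t$, and the difficulty is to make it injective.

We first arrange that the limit identifies only points with the same backward lifetime (§4). Lifetime is only semicontinuous, but an average over many frequency cutoffs turns this information into a cross-section that identified orbits meet at nearly the same time. Matching orbits on that section shrinks the point inverses (§5).

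Conjugacy through a cross-section is classical [Ar], and is also central in [LLS]. From infinite-dimensional topology we borrow Klee's shear trick [Kl] and the inductive convergence argument for compositions of homeomorphisms [AB]. We also use Dugundji's extension theorem, Schauder's fixed point theorem, and invariance of domain for injective maps that are locally of the form identity plus compact [De].

## 2. Fibre contractions

Theorems A–C follow from one result on skew products.

### Setting

In §§2–6, $X\subset Y$ are infinite-dimensional reflexive spaces with the approximation property. On both, $T_t$ is a $C_0$ semigroup, compact for $t>0$, with norm at most $e^{-2t}$. Moreover
$$\|T_t\|_{Y\to X}\le\kappa(t):=C_0t^{-\alpha}e^{-2t}.$$
There are finite-rank projections $P_n:Y\to X$ that commute with $T_t$ and satisfy $P_nP_m=P_{\min(n,m)}$. The space $\bigcup P_nX$ is dense in $X$ and in $Y$, and $\bigcup P_n^*X^*$ is dense in $X^*$. The norms of the $P_n$ may be unbounded.

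Let $\xi\cdot t$ be a continuous flow on a compact metric space $M$, and put $Z=M\times X$. Let $G:Z\to Y$ be continuous, with $G(\xi,0)=0$, and Lipschitz in $x$ on bounded sets, uniformly in $\xi$. Assume that on some ball $\|x\|\le r_0\le1$ its Lipschitz constant $\ell$ satisfies
$$\ell\int_0^\infty\kappa(t)e^t\,dt\le\tfrac14.\tag{2}$$
Let $S_t(\xi,x(0))=(\xi\cdot t,x(t))$ be the local semiflow defined by
$$x(t)=T_tx(0)+\int_0^tT_{t-s}G(\xi\cdot s,x(s))\,ds.\tag{3}$$
Its basin $\mathcal B$ is the set of points whose solution is global and satisfies $x(t)\to0$.

For $z=(\xi,x)$ write $\|z\|=\|x\|$, $P_nz=(\xi,P_nx)$ and $T_tz=(\xi\cdot t,T_tx)$. Sums and differences are taken within a fibre.

Let $\hat X$ be the inverse limit of the spaces $P_nX$, that is, the space of formal series, and let $\hat Z=M\times\hat X\supset Z$. On $\hat X$ the semigroup $T_t$ extends to a group. Define seminorms
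$$\|x\|_n=\min\{\|y\|:y\in X,\ P_ny=P_nx\}.$$
They increase with $n$, and $\|T_tx\|_n\le e^{-2t}\|x\|_n$ for $t\geq0$. By reflexivity they converge on $X$ to $\|x\|_\infty:=\|x\|$. Put
$$\rho_n=d_M(\xi,\xi')+\|x-x'\|_n,\qquad\rho=\rho_\infty,\qquad d=d_M(\xi,\xi')+\sum_{n\ge1}2^{-n}\min(1,\|x-x'\|_n).$$
The metric $d$ gives the topology of $\hat Z$. On bounded subsets of $Z$ it gives the weak topology in $x$. We call bounded $d$-compact subsets of $Z$ *w-compact*. Otherwise $Z$ carries the metric $\rho$.

A *chain* is a sequence of w-compact, forward $S$-invariant sets $K_j\subset\mathcal B$ such that $K_1$ is a neighbourhood of $M\times\{0\}$ and $K_{j+1}$ contains the closed $r_j$-neighbourhood of $K_j$, for some decreasing sequence $r_j>0$.

Let $\Xi\subset M$ be closed and backward invariant. Our hypothesis on a chain is:

**(BU)** If $z,z'\in\bigcup K_j$ and $S_tz=S_tz'$ lies over $\Xi$, then $z=z'$.

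**Theorem D.** *Assume (BU). There are an open, forward $T$-invariant set $U\supset M\times\{0\}$ in $Z$ and a continuous fibre-preserving surjection $H:U\to\bigcup K_j$ with $HT_t=S_tH$. The map $H$ fixes $M\times\{0\}$, is locally of the form identity plus compact, and is injective over $\Xi$.*

### Galerkin flows

Approximate the compact strict contractions $T_{1/m}$ in norm by finite-rank operators, and pass to a subsequence of $(P_n)$. This gives contractions $J_m$ of $X$ and $I_m$ of $Y$, converging strongly to the identity, with $J_m=J_mP_m$ and $I_mY\subset P_mX$. Let $R_b$ denote radial retraction onto the ball of radius $b$. Put
$$G_m(\xi,x)=I_mG(\xi,R_mJ_mx),\qquad G_0=0,\qquad G_\infty=G,\qquad P_0=0.$$
Then $G_m\to G$ uniformly on compact sets. On $\{\|x\|_m\le b\}$, with $b\le m$, the map $G_m$ is Lipschitz for $\|\cdot\|_m$, with the constant that $G$ has on the ball of radius $b$.

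For finite $m$, equation (3) with $G_m$ in place of $G$ defines a complete flow $S^m_t$ on $\hat Z$. It is an ordinary differential equation on $P_mX$ and equals $T_t$ on the complement. Its basin $\mathcal B_m=\{z:\|S^m_tz\|_m\to0\}$ is open.

A *switched trajectory* $v(t)$, $t\ge0$, solves (3) with $G$ replaced by $G_{l(s)}$, where $l$ is a step function. The values of $l$ are its *levels*. If the levels are at most $n\le\infty$, then (2) gives
$$\|v(t)\|_n\le2e^{-t}\|v(0)\|_n\qquad\text{whenever }\|v(0)\|_n\le r_0/2.\tag{4}$$

**Lemma 1.** *Let $z_i$ be bounded in $Z$ with $d(z_i,z)\to0$, and suppose $S_tz$ exists on $[0,t_0]$. Let $v_i$ be switched trajectories from $z_i$ with levels in $[k_i,\infty]$, where $k_i\to\infty$. Then $v_i$ exists on $[0,t_0]$ for large $i$, and*
$$v_i(t)-T_tz_i\to S_tz-T_tz\quad\text{in }X,\text{ uniformly on }[0,t_0].$$

*Proof.* Call the two sides $e_i(t)$ and $e(t)$. Split the integrand for $e_i-e$ into
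$$G_{l_i(s)}(T_sz_i+e_i)-G_{l_i(s)}(T_sz_i+e)\quad\text{and}\quad G_{l_i(s)}(T_sz_i+e)-G(T_sz+e).$$
The first term is $O(\|e_i-e\|)$ as long as $\|e_i-e\|\le1$. The second is bounded, and it tends to zero for each $s>0$ because $T_s$ is compact. By Hölder's inequality, the convolution of its norm with $\kappa$ tends to zero uniformly. The singular Gronwall inequality and continuation finish the proof. ∎

Thus, if $t_i\to t$, then $v_i(t_i)\to S_tz$ in $d$. The convergence holds in $\rho$ if $t>0$, or if $z_i\to z$ in $\rho$.

**Lemma 2.** *Every w-compact subset of $\mathcal B$ is attracted uniformly to $M\times\{0\}$. There is a chain with union $\mathcal B$, and every neighbourhood of $M\times\{0\}$ contains a chain.*

*Proof.* For $t>0$ the condition $\|S_tz\|<r_0/2$ is $d$-open on bounded sets, by Lemma 1. Together with (4), this gives uniform attraction. It also shows that $\mathcal B$ is $d$-open in each closed ball, so $\mathcal B$ is a countable union of w-compact sets.

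Let $K\subset\mathcal B$ be w-compact. Its closed $r$-neighbourhoods are w-compact and decrease to $K$, so they lie in $\mathcal B$ for small $r$. If $K$ is a neighbourhood of $M\times\{0\}$, its forward orbit is swept out in bounded time, and so is w-compact. Alternating these operations, and adjoining the sets of the countable union, gives a chain with union $\mathcal B$.

For the last claim let $K_j=\{z:\sup_t\|S_tz\|\le b_j\}$, where $b_j$ increases strictly to a small limit. These sets are invariant, and they are w-compact by Lemma 1. Suppose $z_i\in K_j$ and $\rho(z_i,z_i')\to0$. Passing to a common $d$-limit, Lemma 1 gives $\|S_tz_i'\|-\|S_tz_i\|\to0$ uniformly on $[0,1]$. For $t\ge1$, (4) gives $\|S_tz_i'\|\le\|z_i'\|$. Hence $z_i'\in K_{j+1}$ eventually, which proves that $r_j$ exists. ∎

From now on fix a chain satisfying (BU). Define the cylinders
$$K_j^n=\{z\in\hat Z:P_nz\in P_nK_j\}.$$
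They are closed and decrease to $K_j$ as $n\to\infty$. If $\rho_n(z,K_j)\le r_j$, then $z\in K_{j+1}^n$.

For trajectories with levels at most $m$, the integral in (3) depends only on $P_mv(0)$. So we may always replace a starting point in $K_j^m$ by a point of $K_j$ with the same projection. In particular, every sequence $z_m\in K_j^m$ has a subsequence that $d$-converges to some $z\in K_j$, and along it $S^m_{t_m}z_m\to S_tz$ in $d$ whenever $0\le t_m\to t$.

**Lemma 3.** *Fix $j$. There are $C$ and positive numbers $\delta_k\downarrow0$ such that the following hold for all large $k$, all finite $m\ge k$, all switched trajectories with levels in $[k,m]$, and all $t\ge0$.*

*(a) If $v(0)=z\in K_j$, then $\|v(t)-S_tz\|\le\delta_k$. Hence two trajectories from the same point of $K_j^m$ differ by at most $2\delta_k$.*

*(b) If $v,v'$ have the same switching and start at points $z,z'\in K_j^m$ of one fibre, then*
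$$\|v(t)-v'(t)-T_t(z-z')\|\le Ce^{-t}\|z-z'\|_m.$$

*(c) If $v(0)=z\in K_j^m$, then $\|v(t)-T_tz\|\le Ct^{1-\alpha}$.*

*Proof.* On bounded time intervals, (a) follows from Lemma 1 and compactness. For later times use uniform attraction and (4).

By (a), $\|v(t)\|_m$ is uniformly bounded, and is at most $r_0$ after a uniform time $t_0$. The bound gives (c). Gronwall's inequality up to time $t_0$, and (2) afterwards, give $\|v(t)-v'(t)\|_m\le Ce^{-t}\|z-z'\|_m$. Inserting this in (3) gives (b). ∎

**Convention.** Each proof in §§3–5 involves finitely many of the sets $K_j$. We write $r$ for the least of their numbers $r_j$, and take $\delta_k$ for the largest set. Constants $C$ depend only on these sets, and not on any level. We take $k$ so large that all quantities $C\delta_k$ that occur are less than $r$.

## 3. Two constructions of homeomorphisms

A map between subsets of $\hat Z$ is *finite* if it has the form $z\mapsto z+e(P_nz)$ for some $n$, with $e$ continuous and $P_nX$-valued. A *finite conjugacy* $S^m\to S^k$ is a finite homeomorphism $h:\mathcal B_m\to\mathcal B_k$ with $hS^m_t=S^k_th$ for all real $t$.

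Compositions and inverses of finite conjugacies are finite conjugacies. They restrict to $\rho$-homeomorphisms between open subsets of $Z$.

**Lemma 4 (switching).** *Let $k,m\le n<\infty$, and consider trajectories with levels in $\{k,m\}$. Let $\chi:\hat Z\to[0,1]$ be a continuous function of $P_nz$ that vanishes for small $\|z\|_n$ and has a positive lower bound for large $\|z\|_n$. Assume that $\|v(t)\|_n\le Ce^{-t}\|v(0)\|_n$ whenever $\chi(v(0))<1$. Put*
$$V(z)=\sup\{e^t\chi(v(t)):t\ge0,\ v(0)=z\}.$$
*For $z\in\mathcal B_m$ with $\|z\|_n\ne0$, there is a unique real $\sigma=\sigma(z)$ with $V(S^m_{-\sigma}z)=\frac12$. Define*
$$h(z)=S^k_\sigma S^m_{-\sigma}z,$$
*and put $\sigma(z)=\infty$ and $h(z)=z$ if $\|z\|_n=0$. Then $h$ is a finite conjugacy $S^m\to S^k$. Its inverse is obtained by exchanging $k$ and $m$.*

*Proof.* Clearly $V\ge\chi$, and $V=0$ for small $\|z\|_n$. Concatenating trajectories gives
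$$V(S^l_tz)\le e^{-t}V(z),\qquad l\in\{k,m\},\ t\ge0.\tag{5}$$
The function $V$ is lower semicontinuous. On the open set $\{\chi<1\}$ only locally bounded times contribute to the supremum. For such times $P_nv(t)$ is continuous in $P_nz$, uniformly in the switching. So $V$ is continuous on that set, and $\min(V,1)$ is continuous everywhere.

If $V(z)\le1$, then $\chi(S^m_tz)\le e^{-t}$. Taking one large $t$ shows that $\{V\le1\}$ is bounded for $\|\cdot\|_n$.

Along an orbit in $\mathcal B_m$, $V$ vanishes at large times. If $V\le1$ along the whole orbit, the orbit is bounded and $V\equiv0$ on it by (5). The decay hypothesis then forces $\|z\|_n=0$. Every other orbit therefore meets $\{V=\frac12\}$, and by (5) it does so exactly once. The same holds for $S^k$, and $\{V=\frac12\}$ lies in both basins.

The sets $\{\sigma>s\}$ and $\{\sigma<s\}$ are open, so $\sigma$ is continuous into $(-\infty,\infty]$. Finally $\|h(z)\|_n\le C'e^{-\sigma(z)}$ for $\sigma(z)\ge0$, which gives continuity of $h$ where $\sigma=\infty$. ∎

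Note that $\sigma(S^m_tz)=\sigma(z)+t$, and that $\sigma(z)\ge0$ exactly when $V(z)\le\frac12$.

For $j\ge2$, large $k$, and $k\le m\le n_1\le\dots\le n_N$, the *switch around $K_j$* is the map of Lemma 4 for
$$\chi=\frac1N\sum_{i=1}^N\chi_{n_i},\qquad\chi_n(z)=\min\{1,\rho_n(z,K_j)/r\}.$$
The functions $\chi_n$ increase with $n$, and $\chi_n(z)<1$ implies $z\in K_{j+1}^n$. So Lemma 3(b), with $z'$ on the zero section, verifies the decay hypothesis. Parts (a) and (c) give
$$\sigma(z)\ge0\ \Longrightarrow\ z\in K_{j+1}^{n_1}\ \text{ and }\ \|h(z)-z\|\le\min\{2\delta_k,\ C\sigma(z)^{1-\alpha}\},\tag{6}$$
$$V=0\quad\text{on }K_{j-1}^{n_N}.\tag{7}$$
In particular, $h$ and $h^{-1}$ move points of $K_{j-1}$ by at most $2\delta_k$.

**Lemma 5 (shears).** *Let $K\subset K_j$ be $\rho$-compact, and let $e:K\to X$ be continuous with $\|e\|\le\delta<r/8$. For every $k$ and every $0<\lambda<\delta$ there is a finite homeomorphism $\psi$ of $\hat Z$, equal to the identity outside $K^k_{j+1}$, such that*
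$$\|\psi(z)-z\|\le2\delta\ \text{ on }\hat Z,\qquad\|\psi(z)-z-e(z)\|\le\lambda\ \text{ on }K.$$

*Proof.* By Dini's theorem, $\rho_n\to\rho$ uniformly on $K\times K$. A partition of unity therefore gives $n$ and a Lipschitz map $\tilde e:M\times E\to E$, where $E=P_nX$, with $\|\tilde e\|\le\delta$ and $\|\tilde e(P_nz)-e(z)\|\le\lambda/3$ on $K$.

Fix a basis $e_1,\dots,e_q$ of $E$. Given $\gamma>0$, choose $l\ge n$ so that the $X$-components of $K$ lie within $\gamma$ of $P_lX$. Take an Auerbach basis $f_1,\dots,f_q$ of a $q$-dimensional subspace of some $(P_{l'}-P_l)^*X^*$ with $l'>l$. By the Hahn–Banach theorem, reflexivity and density, there are $w_i\in\bigcup_mP_mX$ with $\|w_i\|\le2$ and $f_i(w_{i'})=\delta_{ii'}$. Put
$$\pi x=\sum_i f_i(x)e_i,\qquad\iota e_i=(I-P_n)w_i.$$
Then $\pi\iota=\mathrm{id}_E$, $\pi P_n=0$ and $P_n\iota=0$. Also $\|\iota\|\le C_n$, and $\|\pi x\|\le C_n\gamma$ on $K$, with $C_n$ independent of $\gamma$.

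Let $R$ retract $E$ radially onto a ball containing the projection of $K$. Let $b(z)\in[0,1]$ be a Lipschitz function of $\rho_k(z,K)$, equal to $1$ below $r/4$ and to $0$ above $r/2$. Let $\psi_1,\psi_2$ be the time-one maps of the fibrewise vector fields
$$\mu\,b(z)\,\iota R(P_nx),\qquad b(z)\,\tilde e(\xi,\pi x/\mu).$$
Choose $\mu>0$, independently of $\gamma$, so that the first field has norm at most $\lambda/3$.

Starting from $K$, we have $b=1$ throughout, and each field is constant along its own trajectory. So $\psi=\psi_2\psi_1$ is given on $K$ by
$$\psi(z)=z+\mu\,\iota P_nx+\tilde e(\xi,P_nx+\pi x/\mu).$$
Now take $\gamma$ small. ∎

## 4. Preserving backward lifetimes

**Lemma 6.** *Fix $j$ and $\eta>0$. For all large $k$ the following holds. Given $t,\varepsilon>0$, there is $\theta>0$ such that for every large $m$ there is a finite conjugacy $h_m:S^m\to S^k$ with these properties.*

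*(i) The maps $h_m^{\pm1}$ move points of $K_{j+3}$ by at most $\eta$.*

*(ii) If $z\in K_{j+3}$ lies over $\Xi$ and $d(z,S_tK_j)\le\theta$, then $d(h_mz,S^k_tK_{j+1})<2\varepsilon$.*

The point is that $\theta$ does not depend on $m$.

*Proof.* Write $\Phi=S^k$.

*Step 1.* We find a finite homeomorphism $\psi$, equal to the identity outside $K_{j+1}^k$, with $\|\psi-I\|\le2\delta_k$ and
$$d\bigl(\Phi_{t-s}\psi(y),\Phi_tK_{j+1}\bigr)\le\varepsilon\qquad\text{for }0\le s\le t\text{ and }y\in S_sK_j\text{ over }\Xi.\tag{8}$$
Any such $\psi$ maps $K_j$ into $K_{j+1}$, and $\Phi$ is uniformly $d$-continuous on $[0,t]\times K_{j+1}$. So (8) is automatic for $s\le s_0$, for some $s_0\in(0,t)$ independent of $\psi$.

Let
$$\Gamma=\{(s,y):s_0\le s\le t,\ y\in S_sK_j\text{ lies over }\Xi\},$$
and let $K$ be its projection to $Z$. Both sets are $\rho$-compact by Lemma 1. Since $K_j$ is invariant, $(s,y)\in\Gamma$ implies $(s',y)\in\Gamma$ for $s_0\le s'\le s$.

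By (BU), Lemma 1 and compactness, the formula
$$e(s,S_sp)=\Phi_sp-S_sp,\qquad p\in K_j,$$
defines a continuous map $\Gamma\to X$ with $\|e\|\le\delta_k$. Extend it to $[s_0,t]\times K$ with the same bound. For large $\nu$ define the continuous function
$$\tau(y)=\max\{s-\nu\rho(y,y'):(s,y')\in\Gamma\},\qquad y\in K.$$
If $(s,y)\in\Gamma$, then $\tau(y)\ge s$. A maximizer $y'$ satisfies $\rho(y,y')\le t/\nu$ and $(\tau(y),y')\in\Gamma$. Hence
$$y'+e(\tau(y),y')\in\Phi_{\tau(y)}K_j\subset\Phi_sK_{j+1}.$$
As $\nu\to\infty$, this point becomes uniformly close to $y+e(\tau(y),y)$. Applying Lemma 5 to $y\mapsto e(\tau(y),y)$, with $\nu$ large and $\lambda$ small, gives (8).

*Step 2.* Choose $n\ge k$ such that $\psi$ involves only $P_nz$, and put
$$\Theta=\|I-P_n\|\sup_{z\in K_{j+6}}\|z\|.$$
For $m>n$ define $a(z)\in(-\infty,\infty]$ by
$$\|T_{-a(z)}(I-P_n)x\|_m=\Theta,$$
with $a=\infty$ if $\|(I-P_n)x\|_m=0$. This function is continuous, and it is nonnegative on $K_{j+6}^m$. It satisfies $a\circ\psi=a$ and $a\circ\Phi_s=a+s$. Put
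$$\Psi_m(z)=\Phi_{a(z)}\,\psi\,\Phi_{-a(z)}z,$$
with $\Psi_mz=z$ if $a(z)=\infty$. This map commutes with $\Phi$, and replacing $\psi$ by $\psi^{-1}$ gives its inverse. Since $\psi$ preserves $K_{j+1}^k$ and is the identity elsewhere, Lemma 3(b) gives
$$\|\Psi_m^{\pm1}z-z\|\le Ce^{-a(z)}\delta_k\qquad\text{if }a(z)\ge0.$$
So $\Psi_m^{\pm1}$ are continuous also where $a=\infty$, and $\Psi_m$ is a finite conjugacy $S^k\to S^k$.

Let $h_m^0:S^m\to S^k$ be the switch around $K_{j+5}$ with $N=1$ and $n_1=m$. Set $h_m=\Psi_mh_m^0$.

The section $\{V=\frac12\}$ lies in $K_{j+6}^m$, so $a(h_m^0z)\ge\sigma(z)$. Therefore
$$\|h_mz-z\|\le C\delta_k\qquad\text{if }\sigma(z)\ge0.\tag{9}$$
By (7) this covers $K_{j+3}$. Also $\Psi_m^{-1}$ moves points of $K_{j+3}$ by at most $C\delta_k$, hence into $K_{j+4}$, where $(h_m^0)^{-1}$ moves points by at most $2\delta_k$. This proves (i).

*Step 3.* Suppose no $\theta$ gives (ii). Then along a sequence $m\to\infty$ there are $z_m\in K_{j+3}$ with
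$$d(h_mz_m,\Phi_tK_{j+1})\ge2\varepsilon,\tag{10}$$
and $z_m\to S_tp$, where $p\in K_j$ and $S_tp$ lies over $\Xi$. In this step limits are in $d$ unless stated otherwise, and we pass to subsequences freely.

Let $t_m=\min(t,\sigma(z_m))\to u$ and $p_m=S^m_{-t_m}z_m$. Then $\sigma(p_m)\ge0$, so $p_m\in K_{j+6}^m$. Hence $p_m\to p'\in K_{j+6}$ with $S_up'=S_tp$. By (BU),
$$p'=S_{t-u}p\in K_j.$$
Also $h_mz_m=\Phi_{t_m}h_mp_m$.

If $u=t$, then by (9) the points $h_mp_m$ converge to a point of $K_{j+1}$. This contradicts (10).

If $u<t$, then eventually $V(p_m)=\frac12$, so $h_mp_m=\Psi_mp_m$. We claim that $a(p_m)\to0$.

Suppose instead that $a(p_m)\ge s>0$, and put $q_m=\Phi_{-s}p_m$. Then $\|(I-P_n)q_m\|_m\le\Theta$ and $P_nq_m$ converges, so $\|q_m\|_m$ is bounded. Choose a bounded sequence $q_m'\in Z$ with $P_mq_m'=P_mq_m$. Since $T_s$ is compact and $\Phi_s-T_s$ has finite-dimensional range, $\Phi_sq_m'\to p'$ in $\rho$. Thus $\rho_m(p_m,K_j)\to0$. By (7), $V(p_m)=0$ eventually, which is a contradiction.

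The claim gives $h_mz_m\to\Phi_u\psi(S_{t-u}p)$. The point $S_{t-u}p$ lies over $\Xi$, because $\Xi$ is backward invariant. So (8) contradicts (10). ∎

Call $g:K_j\to Z$ a *limit map from level $k$* if it is a uniform limit in norm of finite conjugacies $S^k\to S^{k_i}$ with $k_i\to\infty$. Such a map preserves fibres and is $d$-continuous. By Lemma 1,
$$g(S^k_tz)=S_tg(z)\qquad\text{if }t\ge0,\quad z,S^k_tz\in K_j,\quad g(z)\in\mathcal B.$$

**Proposition 7.** *Fix $j$ and $\eta>0$. For every large $k$ there is a limit map $g:K_{j+2}\to Z$ from level $k$, with $\|g-I\|\le\eta$, such that for all $t\ge0$ and all $z\in K_{j+2}$ over $\Xi$,*
$$g(z)\in S_tK_j\ \Longrightarrow\ S^k_{-t}z\in K_{j+2}.$$

*Proof.* We may assume $\eta<r$. Let $(t_i)$ list every positive rational infinitely often. Start with $k_1=k$, $H_1=I$ and $\eta_1=\eta/2$.

Suppose $H_i:S^k\to S^{k_i}$ has been constructed, with $k_i$ large enough for Lemma 6 with tolerance $\eta_i$. Choose $\varepsilon_i$ so that $H_i^{-1}$ takes points of $K_{j+3}$ at $d$-distance less than $2\varepsilon_i$ to points at $d$-distance less than $1/i$. Lemma 6, applied with $t_i$ and $\varepsilon_i$, provides $\theta_i$. Put $\eta_{i+1}=\frac12\min(\eta_i,\theta_i)$. Then choose $m=k_{i+1}>k_i$ large enough for this new tolerance too, and set $H_{i+1}=h_m^{-1}H_i$.

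The displacements sum to at most $\eta$. Hence $H_i$ converges uniformly on $K_{j+2}$ to a limit map $g$, and $\|g-H_{i+1}\|\le\theta_i$. For the same reason, $H_iK_{j+2}\subset K_{j+3}$ and $H_i^{-1}K_{j+1}\subset K_{j+2}$.

Let $g(z)\in S_tK_j$, with $z$ over $\Xi$ and $t=t_i$. Applying Lemma 6(ii) to $H_{i+1}z$ gives $d(H_iz,S^{k_i}_tK_{j+1})<2\varepsilon_i$. Applying $H_i^{-1}$ gives $d(z,S^k_tK_{j+2})<1/i$. This holds for infinitely many $i$, so $z\in S^k_tK_{j+2}$.

For irrational $t$, use $S_tK_j\subset S_{t'}K_j$ with rational $t'\uparrow t$. ∎

## 5. Shrinking point inverses

**Proposition 8.** *Fix $j$ and $\eta>0$. For every large $k$ the following holds. For every $\varepsilon>0$ there is a limit map $f:K_j\to Z$ from level $k$, with $\|f-I\|\le\eta$, such that $f(y)=f(y')$ over $\Xi$ implies $d(y,y')<\varepsilon$.*

*Proof.* We choose first a large time $t_*$, then a large integer $N$ and a small $\lambda>0$, and then a large $m\ge k$. Let $g:K_{j+7}\to Z$ be the limit map from level $m$ given by Proposition 7, with index $j+5$ and tolerance $\lambda$.

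Write $z(t)=S^m_tz\in\hat Z$ for real $t$. Let
$$\mathcal R=\{(z,z')\in K_{j+1}\times K_{j+1}:\ g(z)=g(z')\text{ lies over }\Xi\}.$$
This relation is symmetric and $d$-compact.

*Step 1: related points have close pasts.* Let $(z,z')\in\mathcal R$, $t\ge0$ and $z(-t)\in K_{j+4}$. Then
$$g(z')=g(z)=S_tg(z(-t))\in S_tK_{j+5}.$$
By Proposition 7, $z'(-t)\in K_{j+7}$. Equivariance and (BU) give $g(z(-t))=g(z'(-t))$. Hence $\|z(-t)-z'(-t)\|\le2\lambda$.

By compactness we can now choose successively $m=n_0<n_1<\dots<n_N$ so that, for $(z,z')\in\mathcal R$, $0\le t\le t_*$ and $0\le i<N$,
$$z(-t)\in K_{j+4}^{n_{i+1}}\ \Longrightarrow\ \|z(-t)-z'(-t)\|_{n_i}\le3\lambda.\tag{11}$$
Indeed, if no $n_{i+1}$ worked, a limit of counterexamples would satisfy $z(-t)\in\bigcap_nK_{j+4}^n=K_{j+4}$ and $\|z(-t)-z'(-t)\|_{n_i}\ge3\lambda$.

Let $h:S^m\to S^k$ be the switch around $K_{j+2}$ with these $n_1,\dots,n_N$. Put $f=gh^{-1}$ on $K_j$. This is a limit map from level $k$, and $\|f-I\|\le2\delta_k+\lambda\le\eta$. Since $h^{-1}K_j\subset K_{j+1}$, it remains to show that $d(hz,hz')<\varepsilon$ for $(z,z')\in\mathcal R$.

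*Step 2: $V$ nearly agrees on related pasts.* Let $(z,z')\in\mathcal R$ and $0\le t\le\min(t_*,\sigma(z))$. We claim that
$$\|z(-t)-z'(-t)\|_m\le3\lambda,\qquad V(z'(-t))\le V(z(-t))+\beta,\tag{12}$$
where $\beta=e^{t_*}(1/N+C\lambda)$.

By (6), $z(-t)\in K_{j+3}^{n_1}$. So (11) gives the first inequality, and therefore $z'(-t)\in K_{j+4}^m$.

Let $v,v'$ be trajectories from $z(-t),z'(-t)$ with the same switching between the levels $k$ and $m$. By Lemma 3(a), $v(s)$ and $v'(s)$ are within $2\delta_k$ of $z(s-t)$ and $z'(s-t)$ respectively. Applying Lemma 3(b) to both pairs and subtracting gives
$$\|(v-v')(s)-(z-z')(s-t)\|\le C\lambda.\tag{13}$$

If $s\ge t$, then $v'(s)$ is within $3\delta_k$ of $K_{j+1}$, so $\chi(v'(s))=0$.

If $s\le t$, then for $1\le i<N$,
$$\chi_{n_i}(v'(s))\le\chi_{n_{i+1}}(v(s))+C\lambda.\tag{14}$$
This is trivial when $\chi_{n_{i+1}}(v(s))=1$. Otherwise $v(s)\in K_{j+3}^{n_{i+1}}$, so $z(s-t)\in K_{j+4}^{n_{i+1}}$. Then (11) and (13) give $\|v(s)-v'(s)\|_{n_i}\le C\lambda$. Now (14) follows, because $\chi_{n_i}$ is $(1/r)$-Lipschitz for $\|\cdot\|_{n_i}$ and $\chi_{n_i}\le\chi_{n_{i+1}}$.

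Average (14) over $i$. The shift of index costs only one term, so
$$\chi(v'(s))\le\chi(v(s))+1/N+C\lambda.$$
Multiplying by $e^s$ and taking suprema proves (12).

*Step 3: conclusion.* Let $(z,z')\in\mathcal R$. By (7) and symmetry we may assume $0\le\sigma(z')\le\sigma(z)$. Put $t=\min(t_*,\sigma(z'))$, $q=z(-t)$ and $q'=z'(-t)$. By (6), $hq$ and $hq'$ lie in $K_{j+4}^m$. Since $hz=S^k_thq$ and $hz'=S^k_thq'$, Lemma 3(b) and (12) give
$$\|hz-hz'\|_m\le Ce^{-t}\bigl(3\lambda+\|hq-q\|+\|hq'-q'\|\bigr).$$

If $t=t_*$, the right side is at most $Ce^{-t_*}$.

Otherwise $\sigma(q')=0$, so $hq'=q'$. Then (12) and (5) give
$$\tfrac12=V(q')\le\tfrac12e^{-\sigma(q)}+\beta.$$
For $\beta\le\frac14$ this implies $\sigma(q)\le4\beta$. By (6), $\|hq-q\|\le C\beta^{1-\alpha}$.

In both cases,
$$d(hz,hz')\le2^{-m}+C\bigl(e^{-t_*}+\lambda+\beta^{1-\alpha}\bigr).$$
The constants $C$ do not depend on $t_*$, $N$, $\lambda$, $m$ or the $n_i$. With the parameters chosen in the stated order, the right side is less than $\varepsilon$. ∎

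## 6. Proof of Theorem D

We construct finite conjugacies $H_i:T=S^0\to S^{k_i}$ and tolerances $\eta_i\le r_i/8$. Each $k_i$ will be large enough for Proposition 8 with index $i$ and tolerance $\eta_i$. In particular $K_i\subset\mathcal B_{k_i}$.

Choose such $\eta_1$ and $k_1$. Obtain $H_1$ from Lemma 4 with the levels $0$ and $k_1$ and
$$\chi(z)=\min\{1,(8\|z\|_{k_1}/r_0-1)_+\}.$$
The decay hypothesis is (4).

Given $H_i$, let $U_i=H_i^{-1}K_i$. This set is w-compact. By uniform continuity of $H_i^{-1}$, Proposition 8 gives a limit map $f$ on $K_i$, with $\|f-I\|\le\eta_i$, such that $fH_i$ separates all pairs in
$$\Delta_i=\{(z,z')\in U_i\times U_i:\ z,z'\text{ lie in one fibre over }\Xi,\ d(z,z')\ge1/i\}.$$
By compactness there is $\theta_i>0$ with $\|fH_iz-fH_iz'\|\ge\theta_i$ on $\Delta_i$. Put
$$\eta_{i+1}=\min(\eta_i/2,\ \theta_i/20,\ r_{i+1}/8).$$
Choose a finite conjugacy $c:S^{k_i}\to S^{k_{i+1}}$, with $k_{i+1}>k_i$ sufficiently large, such that $\|c-f\|\le\eta_{i+1}$ on $K_i$. Set $H_{i+1}=cH_i$.

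On $U_i$ we have $\|H_{i+1}-H_i\|\le2\eta_i$, so $U_i\subset\operatorname{int}U_{i+1}$. Thus $U=\bigcup U_i$ is open, and $H=\lim H_i$ exists on $U$. On $U_i$,
$$\|H-H_i\|\le r_i/2,\qquad\|H-fH_i\|\le5\eta_{i+1}\le\theta_i/4.$$
The second estimate shows that $H$ separates the pairs in each $\Delta_i$. So $H$ is injective over $\Xi$. On each $U_i$, the map $H-I$ is a uniform limit of continuous maps with compact range. So $H$ is continuous and locally identity plus compact.

The first estimate gives $H(U_i)\subset K_{i+1}$. For $y\in K_{i-1}$, the compact map $z\mapsto y+z-HH_i^{-1}z$ sends the closed ball of radius $r_i/2$ about $y$, in its fibre, into itself. Schauder's theorem gives $y\in H(U_i)$. Hence $H(U)=\bigcup K_i$.

For $z\in U$ and $t\ge0$, Lemma 1 gives
$$H_iT_tz=S^{k_i}_tH_iz\to S_tHz\quad\text{in }\rho.$$
So $H_iT_tz\in K_i$ for large $i$. Therefore $T_tz\in U$ and $HT_tz=S_tHz$.

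Finally, $H_1$ fixes $M\times\{0\}$, so this set lies in $U$. Its image under $H$ is a compact subset of $\mathcal B$ that each $S_t$ maps onto itself. By uniform attraction, that image is $M\times\{0\}$. ∎

## 7. Proofs of Theorems A, B and C

We return to (1) and translate $u_*$ to $0$, so that $F(0)=0$.

### Choice of a linear part

Replace $Y$ by the extrapolation space $Y^{-\epsilon}$ and $\alpha$ by $\alpha+\epsilon<1$. This preserves (H), $X$ and the semiflow, and it makes $B=DF(0):X\to Y$ compact.

Let $P_n$ be the Riesz projection of $A$ for the eigenvalues of modulus at most $n$. By the approximation property and completeness, $B$ is a norm limit of operators of the form $B_0=P_{n_0}B_0P_{n_0}$. Write (1) as
$$\dot u=L_0u+Q(u),\qquad L_0=-A+B_0,\qquad Q=F-B_0.$$
For $n\ge n_0$, the operator $L_0$ commutes with $P_n$ and equals $-A$ on $(I-P_n)X$. Taking $B_0$ close to $B$ and then $r>0$ small, we make the Lipschitz constant $\ell_1$ of $Q$ on $\{\|u\|\le3r\}$ as small as we wish.

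Rescale time so that $\sigma(L)\subset\{\operatorname{Re}\lambda\ge0\}\cup\{\operatorname{Re}\lambda<-2\}$. For $B_0$ near $B$, the operator $L_0$ has corresponding spectral projections $\Pi$ and $\Pi'=I-\Pi$. The rank of $\Pi$ is finite and is the same as for $L$. For $t>0$,
$$\|e^{-tL_0}\Pi\|_{Y\to X}\le Ce^{t/2},\qquad\|e^{tL_0}\Pi'\|_{Y\to X}\le Ct^{-\alpha}e^{-2t},$$
and $\|e^{tL_0}\Pi'\|\le Ce^{-2t}$ on both $X$ and $Y$. In the hyperbolic case, the first bound improves to $Ce^{-\omega t}$ with $\omega>0$. All constants are uniform as $B_0\to B$, by the Neumann series for the resolvent on fixed Dunford contours.

Let $T_t$ be the restriction of $e^{tL_0}$ to $\Pi'X$ and $\Pi'Y$, with the equivalent norms $\sup_te^{2t}\|T_t\cdot\|$. With the projections $P_n$, $n\geq n_0$, these data satisfy the linear hypotheses of §2, with uniform constants.

### Proof of Theorem B

Here $\Pi=0$. Take $M=\Xi$ to be a point, $G=Q$, and a chain whose union is the basin. By Theorem D and invariance of domain, $H^{-1}$ conjugates $\varphi_t$ on the basin to $e^{tL_0}$ on an open set.

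Finite-dimensional hyperbolic linear flows with equal dimension and index are globally conjugate [Ar]. Apply this on $P_{n_0}X$, and use the identity on the complement. This conjugates $e^{tL_0}$ to $e^{-tA}$. ∎

### Reduction to a skew product

Let $b(s)=\min\{1,(2-s)_+\}$, and consider the equation
$$\dot u=L_0u+\tilde Q(u),\qquad\tilde Q(u)=b(\|\Pi u\|/r)\,Q(\Pi u+R_r\Pi'u).\tag{15}$$
It agrees with (1) near $0$. Also $\operatorname{Lip}\tilde Q\le C\ell_1$ and $\|\tilde Q\|\le C\ell_1r$.

Put $E=\Pi X$. For small $\ell_1$, the standard Lyapunov–Perron theory ([He, Ch. 6], [CLL]) gives the following two facts.

1. For each $\xi\in E$, equation (15) has a unique solution on $(-\infty,0]$ with $\Pi u(0)=\xi$ and $\sup_{t\le0}e^t\|u(t)\|<\infty$. Its value $W(\xi)=u(0)$ is Lipschitz in $\xi$, with $W(0)=0$ and $\|\Pi'W\|\le C\ell_1r$. The graph $W(E)$ is invariant, and near $0$ it is a local centre-unstable manifold of (1). It carries the flow $\xi\cdot t$ of
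$$\dot\xi=L_0\xi+\Pi\tilde Q(W(\xi)).$$

2. For each $(\xi,y)\in E\times\Pi'X$, equation (15) has a unique solution on $[0,\infty)$ with $\Pi'(u(0)-W(\xi))=y$ and $\sup_{t\ge0}e^t\|u(t)-W(\xi\cdot t)\|<\infty$. Its initial value is
$$\Lambda(\xi,y)=W(\xi)+y+\phi(\xi,y).$$
Here $\phi$ is $E$-valued, continuous, and $C\ell_1$-Lipschitz in $y$, with $\phi(\xi,0)=0$.

Gronwall's inequality gives $\|\xi-\xi'\|\le Ce^{3t/4}\|\xi\cdot t-\xi'\cdot t\|$ for $t\ge0$. Hence $\Lambda$ is injective, and by invariance of domain it is an open embedding.

Define
$$G(\xi,y)=\Pi'\bigl[\tilde Q(\Lambda(\xi,R_ry))-\tilde Q(W(\xi))\bigr].$$
This vanishes for $\|\xi\|\ge3r$, so it extends by zero to the one-point compactification $M$ of $E$. For small $\ell_1$ it satisfies the hypotheses of §2. By the uniqueness in fact 2, $\Lambda$ takes orbits of the resulting skew product $S_t$ to solutions of (15), as long as $\|y\|\le r$.

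Suppose $\Xi$ is a neighbourhood of $0$ and (BU) holds for a sufficiently small chain. By Theorem D and invariance of domain, $\Lambda\circ H$ is an equivariant open embedding near $(0,0)$. By forward uniqueness, it matches orbit segments in both directions. Thus
$$\varphi_t\text{ is locally conjugate to }(\xi,y)\mapsto(\xi\cdot t,T_ty).\tag{16}$$

### Proof of Theorem A

Analytic semigroups are injective, so backward uniqueness is necessary.

Conversely, assume that it holds near $0$. The flow on $E$ comes from a bounded perturbation, with small Lipschitz constant, of an expanding linear field. By the classical Hartman–Grobman theorem, it is conjugate to $e^{tL_0}|_E$. In particular, $0$ has arbitrarily small compact backward invariant neighbourhoods $\Xi$.

Take $\Xi$ and the chain small. An orbit segment in the chain that ends over $\Xi$ lies over $\Xi$ throughout, so $\Lambda$ maps it to a solution of (1) near $0$. Hence (BU) holds. By (16), $\varphi_t$ is locally conjugate to $e^{tL_0}$.

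The same argument, with the same $B_0$, applies to the equation $\dot u=Lu$. Therefore $\varphi_t$ and $e^{tL}$ are locally conjugate.

Now take two such equilibria with equal Morse index. Their operators $L_0$ agree on $(I-P_n)X$ for large $n$, and are hyperbolic with equal index on $P_nX$. So they generate conjugate semigroups. Conversely, a local conjugacy matches the germs of the unstable manifolds, whose dimensions must then agree. ∎

### Proof of Theorem C

Take $\Xi=M$, and a chain so small that $\|\Pi'\Lambda\|\le r$ on its part over $E$. There the nonlinearity in (15) is $b(\|\Pi u\|/r)Q(u)$.

By (L) and completeness, $P_n$ agrees on $X$ with an orthogonal projection of $\mathsf H$. For large $n$ we have $B_0=B_0P_n$ and $\Pi=\Pi P_n$, so both operators are bounded for the norm of $\mathsf H$. Hence the difference $w$ of two solutions of (15) in this region satisfies
$$\|\dot w+\mathsf Aw\|_{\mathsf H}\le C\|w\|_{\mathsf V}.$$
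It has the regularity required in [BT], because $w(0)\in\mathsf V$ and the forcing is bounded in $\mathsf H$. So (BU) holds over $E$. Over the point at infinity, $S_t=T_t$ is injective. This proves (16).

It remains to compare $T_t$ with $e^{tL}$ on the stable subspace $X^s$ of $L$. Apply the construction to $\dot u=Lu$, with the same $B_0$ and with $\Xi=\{0\}$. Condition (BU) holds for a small chain, since $e^{tL}$ is injective. By fact 2, $\Lambda(0,\cdot)$ maps a neighbourhood of $0$ homeomorphically onto a neighbourhood of $0$ in $X^s$. Theorem D and invariance of domain in the fibre over $0$ show that $T_t$ is locally conjugate to $e^{tL}|_{X^s}$. ∎

## 8. Proof of the Corollary

The Stokes operator is sectorial with compact resolvent on $L^p_\sigma$, a complemented subspace of $L^p$. For $0\le\gamma\le1$, the domain of $A^\gamma$ embeds in $H^{2\gamma,p}$, and $D(A^{1/2})=W^{1,p}_{0,\sigma}$ [Gi].

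Its semigroup maps $L^p_\sigma$ and $L^2_\sigma$ boundedly into each other. So $e^{-2tA}u$ is an $L^p$-limit of finite eigenfunction expansions, and letting $t\to0$ proves completeness. The adjoint is the Stokes operator on $L^{p'}_\sigma$, so it is complete as well. The same argument applies to the Laplacian. These properties pass to all spaces in the fractional power scale.

For (i), the bilinear map $(u,v)\mapsto\mathbb P\operatorname{div}(u\otimes v)$ is bounded from $X$ to $Y$, with $\alpha<1$, in each of the following cases.

| $X$ | $Y$ | Reason |
|---|---|---|
| $W^{1,p}_{0,\sigma}$ | $L^p_\sigma$ | $X\subset L^\infty$ |
| $H^1_{0,\sigma}$ | $D(A^{-1/4})$ | $H^1\subset L^6$ and $D(A^{1/4})\subset L^3$ |
| $L^p_\sigma$ | $D(A^{-\alpha})$, $\frac12+\frac D{2p}<\alpha<1$ | $H^{2\alpha,p'}\subset W^{1,(p/2)'}$ |
| $H^s_\sigma(\mathbb T^D)$ | $H^{s-2\alpha}_\sigma$, $\alpha$ near $1$ | Sobolev products, $s>D/2-1$ |

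Thus (H) holds and $F$ is a polynomial, which gives backward uniqueness. In $W^{1,p}_{0,\sigma}$, condition (L) holds with $\mathsf H=L^2_\sigma$, because
$$\|w\cdot\nabla u+v\cdot\nabla w\|_{L^2}\le C\bigl(\|\nabla u\|_{L^p}+\|v\|_{L^\infty}\bigr)\|w\|_{H^1}.$$

For (ii), $X\subset C^1(\overline\Omega)$. Hence $F$ is $C^1$, and (L) holds with $\mathsf H=L^2$. ∎
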